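# Convergent Commutation Relations in Deformation Quantization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Kontsevich's quantization, with logarithmic weights, of an arbitrary holomorphic or real-analytic Poisson structure near a point. The star product diverges in general. We prove that the algebra it defines nevertheless has a presentation by commutation relations which converge, jointly in the deformation parameter and the noncommuting generators. Consequently, every germ of a holomorphic Poisson manifold has a flat quantization over the ring of convergent power series, which is a union of Banach algebras and does not depend on coordinates. At a zero of second order we obtain non-formal products that are meromorphic in Planck's constant on one fixed disc.

## 1 Introduction

A formal deformation quantization [4] of a Poisson manifold is an associative product $f\star g=\sum_k\lambda^kC_k(f,g)$ that deforms the pointwise product in the direction of the Poisson bracket. Kontsevich [12] constructed one for every Poisson structure $\Pi$ on affine space, as a sum over graphs weighted by integrals. The weights can be formed with his harmonic propagator or with the logarithmic one, for which the formality theorem was proved in [1]. Here $\star_\Pi$ always denotes the logarithmic star product.

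Physics requires a number $\hbar$ in place of $\lambda$, but the series usually diverges, even for the Moyal product of two holomorphic germs. Convergence has been established in special situations, see the survey [18] and [2, 3, 9]. An instructive one is due to Schmitt and Schötz [16]. They construct non-formal products on a family of manifolds that includes $\mathbb{CP}^n$ and the hyperbolic disc, and identify the resulting algebras by Wick rotation. Their products have poles at $\hbar=1/k$, which accumulate at zero. Yet the commutators of the generators $z^a\bar z^b$ are linear in $\hbar$. This suggests asking for convergence of the *relations* of the quantum algebra.

For quadratic Poisson structures this is a conjecture of Kontsevich [11, Conjecture 1]. Up to isomorphism, it was verified for toric structures by Lindberg and Pym [13], and for a class of their deformations by Matviichuk, Pym and Schedler [14]. In degree three or more, the relations are in general infinite series in the generators, and Kontsevich expected that generically not even a semi-formal quantization exists [11, Sec. 2.5]. We show that convergence holds with no restriction on the degree. Below, $\|\cdot\|_r$ is the $\ell^1$-norm of the Taylor coefficients with weight $r^{\text{degree}}$.

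**Main Theorem I.** *For every $n$ there is a constant $C_n$ with the following property. Let $\Pi$ be a holomorphic Poisson structure near $0\in\mathbb C^n$ with $\|\Pi\|_{4r}<\infty$. Then there are noncommutative power series $R_k^{ab}$, with $R_1^{ab}$ the symmetrization of $\Pi^{ab}$ and*
$$\|R_k^{ab}\|_r\le r^2\big(C_n\,r^{-2}\|\Pi\|_{4r}\big)^k,$$
*and a surjective homomorphism*
$$\Phi\colon\mathbb C\langle\!\langle X_1,\dots,X_n\rangle\!\rangle[[\lambda]]\to\big(\mathbb C[[x]][[\lambda]],\star_\Pi\big),\qquad \Phi(X_c)=x_c+O(\lambda),$$
*whose kernel is the closed ideal generated by the relations*
$$X_aX_b-X_bX_a=\sum_{k\ge1}\lambda^kR_k^{ab}(X_1,\dots,X_n).\tag{1.1}$$

Thus (1.1) makes sense in any Banach algebra for $\|X_c\|\le r$ and $|\lambda|<r^2/(C_n\|\Pi\|_{4r})$.

Let $\mathcal F$ be the algebra of all convergent series in the noncommuting variables $X_c$ and the central variable $\lambda$, and put $\mathscr A_\Pi=\Phi(\mathcal F)$.

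**Main Theorem II.** *The algebra $\mathscr A_\Pi$ is a dense subalgebra of the star product algebra and an increasing union of Banach algebras. It is flat over $\mathbb C\{\lambda\}$, and $\mathscr A_\Pi/\lambda\mathscr A_\Pi$ is the algebra $\mathbb C\{x\}$ of holomorphic germs. Up to isomorphism, $\mathscr A_\Pi$ depends only on the biholomorphism class of the germ of $\Pi$.*

In particular, real-analytic Poisson germs with isomorphic complexifications have isomorphic convergent quantizations. This is a local counterpart of the Wick rotation of [16] for arbitrary Poisson structures.

The relation $[X_1,X_2]=\hbar\ne0$ has no solution in a Banach algebra, so a statement for fixed $\hbar$ needs a hypothesis. For $\hbar$ in the disc $\Delta=\{|\hbar|<r^2/(C_n\|\Pi\|_{4r})\}$, let $\mathscr A_\hbar$ be the quotient of the Banach algebra $\{f(X):\|f\|_r<\infty\}$ by the closed ideal of the relations (1.1) at $\lambda=\hbar$.

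**Main Theorem III.** *Suppose that $\Pi$ has no constant or linear terms. For all $\hbar\in\Delta$ outside a countable set not containing $0$, symmetrization identifies $\mathbb C[[x]]$ with the $X$-adic completion of $\mathscr A_\hbar$. For the resulting associative products $\star_\hbar$, every Taylor coefficient of $f\star_\hbar g$ is meromorphic on $\Delta$ and holomorphic at $\hbar=0$. The expansion of $\star_\hbar$ at $\hbar=0$ is isomorphic to $\star_\Pi$.*

These results are local, and they concern the logarithmic weights. We make no claim about the harmonic weights or about $^*$-involutions.

The formula for the relations comes from Koszul duality. It was proposed by Shoikhet [17] and established by Calaque, Felder and Rossi [6]. Our contribution is the estimate. Counting graphs loses a factor $k!$, which we recover by summing half of the edges into a determinant. Determinant bounds for fermionic perturbation series go back to Caianiello [5], and Lemma 5.4 uses a form of the Pauli principle known from constructive field theory, see [10]. Near the real axis a further cancellation is needed, which we extract with the maximum principle.

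Section 2 fixes notation, and Section 3 collects estimates in the upper half-plane. The relations are described in Section 4 and estimated in Section 5. Section 6 proves the main theorems. Appendix A justifies the reduction to divergence-free Poisson structures.

## 2 Notation and Conventions

We use commuting variables $x_c$, noncommuting variables $X_c$, and anticommuting variables $\theta_c$ of degree one, for $1\le c\le n$. Multivector fields are elements of $\mathbb C[[x]]\otimes\Lambda[\theta]$, with $\theta_c$ standing for $\partial/\partial x_c$. Thus $\Pi=\sum_{a<b}\Pi^{ab}\theta_a\theta_b$, and the divergence is $\operatorname{div}=\sum_c\partial_{x_c}\partial_{\theta_c}$. Star products are normalized by $x_a\star x_b-x_b\star x_a=\lambda\Pi^{ab}+O(\lambda^2)$.

The norm $\|f\|_r$ is the sum of the absolute values of the coefficients of $f$, each multiplied by $r^d$, where $d$ is the degree in $x$ or $X$. Ideals in rings of formal series are taken closed in the adic topology.

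An expression in $\Pi$ is *natural* if its coefficient of $\lambda^k$ comes from a $\mathrm{GL}_n$-equivariant $k$-linear map. All graph formulas are natural. By equivariance under dilations, each homogeneous component of $\Pi$ of degree $m$ that enters a natural expression changes the degree of the result by $m-2$.

Constants $C$ may change from line to line. They depend only on the dimension and on the exponents involved, never on $k$.

## 3 Geometric Background

### The Propagator

Let $\mathbb H$ be the upper half-plane, and write $y_z=\operatorname{Im}z$. The space $\mathrm{Conf}_k$ of $k$ distinct points of $\mathbb H$, modulo real translations and dilations, has dimension $2k-2$. The logarithmic propagator is
$$\omega(z,w)=\frac1{2\pi\mathrm i}\,\mathrm d\log\frac{z-w}{\bar z-w}.$$
For a directed graph $\Gamma$ on $\{1,\dots,k\}$, let $\omega_\Gamma$ be the product of the forms $\omega_{vw}=\omega(z_v,z_w)$ over its edges $v\to w$.

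**Lemma 3.1.** *If a nonempty set $S$ of vertices spans more than $2|S|-2$ edges, then $\omega_\Gamma=0$.*

*Proof:* The forms of these edges are pulled back from $\mathrm{Conf}_{|S|}$. ∎

Substituting $\mathrm d\bar z=\mathrm dz-2\mathrm i\,\mathrm dy_z$ gives the splitting on which everything rests:
$$2\pi\mathrm i\,\omega(z,w)=G(z,w)\,(\mathrm dz-\mathrm dw)+\frac{2\mathrm i\,\mathrm dy_z}{\bar z-w},\qquad G(z,w)=\frac{-2\mathrm i\,y_z}{(z-w)(\bar z-w)}.\tag{3.1}$$
We put
$$h(z,w)=\frac{y_w}{|\bar z-w|}\le1,\qquad H(z,w)=h(z,w)h(w,z),\qquad\rho(z,w)=\frac{|z-w|}{|\bar z-w|},$$
so that $y_w|G(z,w)|=2H(z,w)/\rho(z,w)$. Moving $z$ or $w$ by a bounded hyperbolic distance changes $h$ and $H$ by a bounded factor.

### Cones and Boxes

Let $\mu$ be half the hyperbolic area, that is, $\mathrm d\xi\,\mathrm dy/(2y^2)$ at $\xi+\mathrm iy$. The *cone* over $z$ is
$$A(z)=\{w\in\mathbb H:\ y_w>y_z,\ |\operatorname{Re}(w-z)|<y_w\}.$$

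**Lemma 3.2.** *The function $\beta(z,w)=\mu(A(w)\setminus A(z))$ satisfies $e^{\beta(z,w)}\le C/h(z,w)$ and $\beta(z,w)-\beta(w,z)=\log(y_z/y_w)$.*

*Proof:* Let $d=|\operatorname{Re}(z-w)|$ and $M=\max\{y_z,y_w,d/2\}\le|\bar z-w|$. The slice of $A(w)\setminus A(z)$ at height $y$ has length $2y$ for $y_w<y<M$, and length $d$ for $y>M$. Hence $\beta(z,w)=\log(M/y_w)+d/(2M)$. ∎

Let $\Lambda=\{2^{-j}(m+\mathrm i):j\in\mathbb N_0,\ m\in\mathbb Z\}$. For $\zeta\in\Lambda$ of height $\eta$ define the *box*
$$B(\zeta)=\{z:\ -\eta/2\le\operatorname{Re}(z-\zeta)<\eta/2,\ \ \eta/2<y_z\le\eta\}.$$
The boxes partition the strip $0<y\le1$. They have measure $1/2$ and bounded hyperbolic diameter, and $|z-\zeta|\le\eta/\sqrt2$ on $B(\zeta)$.

**Lemma 3.3.** *For $a>0$ and $b>1$, the sum $\sum_{\zeta'\in\Lambda}h(\zeta',\zeta)^ah(\zeta,\zeta')^b$ is bounded uniformly in $\zeta\in\Lambda$. For $\sigma>1/2$ and finite $\mathcal Z\subset\Lambda$, we have $\sum_{\zeta,\zeta'\in\mathcal Z}H(\zeta,\zeta')^\sigma\le C|\mathcal Z|$.*

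*Proof:* Suppose $a+b>1$ and fix $\zeta$ of height $\eta$. The points of height $\eta'=2^j\eta$ have spacing $\eta'$. With $M=\max\{\eta,\eta'\}$, they contribute at most $C(M/\eta')\,\eta^a\eta'^bM^{-a-b}$ to the first sum. This equals $C2^{-aj}$ for $j\ge0$ and $C2^{(b-1)j}$ for $j\le0$, which proves the first claim. For the second take $a=b=\sigma$. By symmetry, only $j\ge0$ is needed. ∎

For $\zeta_1=\mathrm i$ and $\zeta_2,\dots,\zeta_k\in\Lambda$, with heights $\eta_v$, we measure the spread of the configuration by
$$L=\mu\Big(\bigcup_vA(\zeta_v)\setminus A(\mathrm i)\Big).$$

**Lemma 3.4.** *For $p>1$ we have $\sum_{\zeta_2,\dots,\zeta_k\in\Lambda}e^{-pL}\le C^kk!$.*

*Proof:* Fix $1<q<p$. Let $U_j=\bigcup_{v\le j}A(\zeta_v)$ and $L_j=\mu(U_j\setminus A(\mathrm i))$. We first show
$$\sum_{\zeta\in\Lambda}e^{-q\mu(A(\zeta)\setminus U_j)}\le C(1+L_j).\tag{3.2}$$
For $t\in2^{\mathbb Z}$, let $N(t)$ count the dyadic intervals of length $t$ that contain $\operatorname{Re}\zeta_v$ for some $v\le j$ with $\eta_v\le t$. The part of the layer $t<y<2t$ above such an interval lies in $U_j$ and has measure $1/4$. The cone $A(\mathrm i)$ meets only the layers with $t\ge1$, each in measure $\log2$. Therefore
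$$\sum_tN(t)\min\{1,t^{1-q}\}\le C(1+L_j).$$

Given $\zeta$ of height $\eta$, let $t\ge\eta$ be the least power of two for which some $v\le j$ has $\eta_v\le t$ and $|\operatorname{Re}(\zeta-\zeta_v)|\le2t$. By minimality, $A(\zeta)$ misses $U_j$ below height $t/2$. Thus the term of $\zeta$ in (3.2) is at most $(2\eta/t)^q$. At most $6N(t)t/\eta$ points of height $\eta$ have a given $t$. Summing over $\eta\le\min\{t,1\}$ and then over $t$ proves (3.2).

Now sum over $\zeta_k,\dots,\zeta_2$ in turn. This gives $\sum e^{-qL}\prod_{j<k}(1+L_j)^{-1}\le C^k$. It remains to note that $L_j\le L$ and $e^{-(p-q)L}(1+L)^k\le C^kk!$. ∎

The last lemma, modelled on the Calderón–Zygmund decomposition, will control vertices of large valence. Given in addition integers $\ell_v\ge0$ with $\sum_v\ell_v\le2k$, put
$$u(w)=\sum_v\ell_vH(\zeta_v,w),\qquad E=\{u>1\},\qquad\mathcal Z=\{\zeta_1,\dots,\zeta_k\}.$$
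Let $\mu'$ be the restriction of $\mu$ to $\mathbb H\setminus E$. Define $\beta'$ and $L'$ like $\beta$ and $L$, with $\mu'$ in place of $\mu$.

**Lemma 3.5.** *We have $\mu(E)\le\pi k$ and $\sum_{\zeta\in\mathcal Z}\sqrt{u(\zeta)}\le Ck$. For $0<\sigma<1$ and $\zeta\in\Lambda$,*
$$\sum_v\ell_vH(\zeta_v,\zeta)\,e^{\sigma\beta'(\zeta_v,\zeta)}\le C\big(1+u(\zeta)\big).$$

*Proof:* We have $u(\xi+\mathrm iy)\le y\,\varphi(\xi)$, where $\varphi(\xi)=\sum_v\ell_v\eta_v/|\xi-\zeta_v|^2$ has integral at most $2\pi k$. Integrating first over $y>\tau/\varphi(\xi)$ gives $\mu(\{u>\tau\})\le\pi k/\tau$. Since $u$ varies by a bounded factor on each box, at most $Ck/\tau$ points of $\Lambda$ have $u>\tau$. The first two claims follow.

Write $\zeta=\xi+\mathrm i\eta$ and $w_j=\xi+\mathrm i2^j\eta$ for $j\ge0$. Call $j$ *active* if the layer $A(\zeta)\cap\{2^j\eta<y\le2^{j+1}\eta\}$ is not contained in $E$. In that case $u(w_j)\le C$.

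For given $v$, let $M=|\bar\zeta_v-\zeta|$. Let $j$ be the largest active index with $2^j\eta\le M$, or $j=0$ if there is none. Each layer has measure $\log2$, and the part of $A(\zeta)\setminus A(\zeta_v)$ above height $M$ has measure at most $1/2$. Hence $e^{\beta'(\zeta_v,\zeta)}\le C2^j$. Moreover $|\bar\zeta_v-w_j|\le2M$, so $H(\zeta_v,\zeta)\le4\cdot2^{-j}H(\zeta_v,w_j)$. The sum is therefore at most
$$Cu(\zeta)+C\sum_{j\text{ active}}2^{-(1-\sigma)j}u(w_j)\le C\big(1+u(\zeta)\big).\qquad∎$$

## 4 Algebraic Point of View

### 4.1 Generators and Relations

By [1], Kontsevich's graph formula with the propagator $\omega$ defines an $L_\infty$-morphism $\mathcal U$ from multivector fields to Hochschild cochains. Its weights are independent of the underlying space. So it is a stable formality morphism in the sense of [7], and it applies to all finite-dimensional graded vector spaces.

We apply it to the exterior algebra $\Lambda[\theta]$. Its multivector fields are again series in $x$ and $\theta$, with the roles of coordinates and directions exchanged. A Poisson structure $\lambda\Pi$ thus gives a curved $A_\infty$-structure $(m_N)_{N\ge0}$ on $\Lambda[\theta][[\lambda]]$.

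Dually, it gives a differential $\delta$ on the *cobar algebra*. This is the completed free algebra on generators $X_I$ of degree $1-|I|$, for nonempty $I\subseteq\{1,\dots,n\}$. Up to the signs of the bar construction, $\delta X_{ab}$ is the coefficient of $\theta_a\theta_b$ in $\sum m_N(\theta_{c_1},\dots,\theta_{c_N})X_{c_1}\cdots X_{c_N}$. We write
$$\delta X_{ab}=X_aX_b-X_bX_a-\sum_{k\ge1}\lambda^kP_k^{ab}(\Pi).\tag{4.1}$$
The graph formula defines $P_k^{ab}(\Pi)$ for every bivector field, and $P_1^{ab}(\Pi)$ is the symmetrization of $\Pi^{ab}$.

**Proposition 4.1.** *For every Poisson structure $\Pi$ with coefficients in $\mathbb C[[x]]$, there are natural elements $\hat x_c=x_c+O(\lambda)$ of $(\mathbb C[[x]][[\lambda]],\star_\Pi)$ on which the series (4.1) vanish.*

*Proof:* We use two known results.

1. Let $\Pi_\varepsilon=\varepsilon\Pi_1+\varepsilon^2\Pi_2+\cdots$ be a formal Poisson structure with polynomial $\Pi_j$, and use the harmonic morphism $\mathcal U^{\mathrm h}$ for both the star product and (4.1). Then the star product algebra $\mathbb C[x][[\varepsilon]]$ is isomorphic to the quotient of $\mathbb C\langle X\rangle[[\varepsilon]]$ by (4.1). The isomorphism is given by a graph formula and sends $x_c$ to $X_c+O(\varepsilon)$ [6, Thm. 2.7 and Rem. 1.2].
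2. Every stable formality morphism is stably homotopic to $\mathcal U^{\mathrm h}\circ g$, where $g$ is the exponential of a degree zero cocycle of the undirected graph complex [7, 8]; see also [20, Sec. 2].

Undirected graphs act in the same way whichever of $x$ and $\theta$ is regarded as the coordinate. By (2), the deformations $\mathcal U(\Pi_\varepsilon)$ and $\mathcal U^{\mathrm h}(g\Pi_\varepsilon)$ are therefore gauge equivalent, through graph formulas, on both $\mathbb C[x]$ and $\Lambda[\theta]$.

On $\mathbb C[x]$ this is an equivalence of star products. On $\Lambda[\theta]$ it induces an isomorphism of cobar algebras. Its degree zero part is a substitution $X_c\mapsto X_c+O(\varepsilon)$ that carries one ideal of relations onto the other. Applying (1) to $g\Pi_\varepsilon$ thus gives natural solutions $\hat x_c$ of the logarithmic relations for $\Pi_\varepsilon$.

By naturality, each Taylor coefficient of $\hat x_c$ depends on a finite jet of the Poisson structure. So the same formulas define $\hat x_c$ for our $\Pi$. The substitution $\lambda=\varepsilon^3$, $x=\varepsilon x'$ is injective on $\mathbb C[[x,\lambda]]$. It turns $\lambda\Pi$ into $\varepsilon\Pi(\varepsilon x')$, which has polynomial coefficients in each order. Hence the relations hold for $\Pi$ as well. ∎

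### 4.2 Integrating over the Boundary Points

Take $k$ copies $x^{(v)},\theta^{(v)}$ of the variables. The odd operators $\tau_{vw}=\sum_c\partial_{x^{(v)}_c}\partial_{\theta^{(w)}_c}$ anticommute with each other and with one-forms. Let $\Omega_k$ be the part of form degree $2k-2$ in
$$\exp\Big(\sum_{v\ne w}\omega_{vw}\tau_{vw}\Big)\prod_{v=1}^k\Pi\big(x^{(v)},\theta^{(v)}\big)\Big|_{\theta^{(1)}=\dots=\theta^{(k)}=\theta}.$$
This is a top form on $\mathrm{Conf}_k$. Its values are series in $x^{(1)},\dots,x^{(k)}$, quadratic in $\theta$, so $\|\Omega_k\|_r$ is a density.

**Lemma 4.2.** $\displaystyle\sum_{a<b}\|P_k^{ab}(\Pi)\|_r\le\frac1{k!}\int_{\mathrm{Conf}_k}\|\Omega_k\|_r$.

*Proof:* The coefficient of $\lambda^k$ in $m_N(\theta_{c_1},\dots,\theta_{c_N})$ is $\pm1/k!$ times the integral of the analogous expression with additional vertices $p_1<\dots<p_N$ on $\mathbb R$. These carry the $\theta_{c_l}$, and all $x^{(v)}$ are finally set to zero. The sign depends only on $k$ and $N$.

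Each $p_l$ can receive at most one edge, and it must receive one to supply $\mathrm dp_l$. An edge from $v$ contributes the derivative $\partial/\partial x^{(v)}_{c_l}$ and the probability measure $y_v\,\mathrm dp_l/(\pi|z_v-p_l|^2)$. The remaining edges form $\Omega_k$.

Integration over the $p_l$ therefore replaces a monomial $x^{(v_1)}_{c_1}\cdots x^{(v_N)}_{c_N}$ of $\Omega_k$ by an expected word: draw one point from the measure of each $v_l$, and write the letters $X_{c_l}$ in the order of these points. This is a convex combination of words of length $N$, so the norm does not increase. ∎

### 4.3 The Modular Extension

Our estimate needs $\operatorname{div}\Pi=0$. To arrange this, we use the standard lift of a Poisson structure to the canonical bundle, cf. [15, 19]. Add variables $x_0,\theta_0$ and put
$$\tilde\Pi=\Pi+(\operatorname{div}\Pi)\,x_0\theta_0.$$
This is the only divergence-free bivector field on $\mathbb C^{1+n}$ that projects to $\Pi$ and is invariant under scaling of $x_0$. It is Poisson because $\operatorname{div}\Pi$ is a Poisson vector field. From $1+m\le2^m$ we get $\|\tilde\Pi\|_{2r}\le\|\Pi\|_{4r}$.

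**Definition 4.3.** For $1\le a<b\le n$, put $R_k^{ab}=P_k^{ab}(\tilde\Pi)$.

By the scaling invariance, these series do not contain $X_0$.

## 5 The Main Estimate

**Theorem 5.1.** *Let $\Pi$ be a bivector field, not necessarily Poisson, with $\operatorname{div}\Pi=0$ and $\|\Pi\|_{2r}<\infty$. Then*
$$\int_{\mathrm{Conf}_k}\|\Omega_k\|_r\le k!\,r^2\big(Cr^{-2}\|\Pi\|_{2r}\big)^k.$$

The case $k=1$ is trivial, so let $k\ge2$. We make three reductions.

- At the cost of a factor $k$, we assume that $z_1$ has the largest imaginary part, and normalize $z_1=\mathrm i$.
- We fix the number $\ell_v$ of edges leaving each vertex $v$. As $\sum_v\ell_v=2k-2$, there are at most $8^k$ choices. Let $\Omega_{k,\ell}$ be the corresponding part of $\Omega_k$.
- We fix the boxes $B(\zeta_v)\ni z_v$, where $\zeta_1=\mathrm i$.

These data determine $\mathcal Z,u,\mu',\beta',L,L'$ as in Section 3, and $L'\ge L-\pi k$. We write $\beta_{vw}=\beta'(\zeta_v,\zeta_w)$ and $H_{vw}=H(\zeta_v,\zeta_w)$. Let $\nu(\zeta)$ be the number of $v$ with $\zeta_v=\zeta$. Throughout we use the exponents
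$$\kappa=\tfrac9{20},\qquad\kappa'=\tfrac15,\qquad\gamma=\tfrac1{40}.$$
What matters is that $1-\gamma-\kappa=\frac{21}{40}>\frac12$, that $\kappa+\kappa'<1$, and that $2\kappa+\kappa'=\frac{11}{10}>1$.

In a monomial of $\Pi$, we call the factors $x_c$ *legs*, the two factors $\theta_c$ *slots*, and the index $c$ their *colour*. An edge joins a leg of its source to a slot of the same colour at its target. Of the $2k$ slots, exactly two remain *free*.

### 5.1 Decay from Vanishing Graphs

Put $f_v=\beta_{1v}-\beta_{v1}$. For $s\in\mathbb C$, define $F(s)$ like $\Omega_{k,\ell}$, but with $e^{s\beta_{vw}}\omega_{vw}$ in place of $\omega_{vw}$ and with the final substitution $\theta^{(v)}=e^{sf_v}\theta$.

**Lemma 5.2.** *At every configuration, $\|\Omega_{k,\ell}\|_r\le e^{-2\kappa L'}\sup_{\operatorname{Re}s=\kappa}\|F(s)\|_r$.*

*Proof:* In $F(s)$, the contribution of a graph $\Gamma$ to $\Omega_{k,\ell}$ is multiplied by $e^{s\,l(\Gamma)}$, where
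$$l(\Gamma)=\sum_{\text{edges }v\to w}\beta_{vw}+\sum_{\text{free slots at }v}f_v.$$
For $z\in\mathbb H$ let $S_z=\{v:z\in A(\zeta_v)\}$. Let $e(z)$ be the number of edges entering $S_z$ from outside, plus the number of free slots in $S_z$. By the definition of $\beta'$,
$$l(\Gamma)=\int_{\mathbb H}\big(e(z)-2\cdot\mathbf 1_{A(\mathrm i)}(z)\big)\,\mathrm d\mu'(z).$$
The number $e(z)$ equals $2|S_z|$ minus the number of edges within $S_z$. If $\omega_\Gamma\ne0$ and $S_z\neq\emptyset$, then $e(z)\ge2$ by Lemma 3.1. Hence $l(\Gamma)\ge2L'$ for every graph that contributes.

It follows that $e^{-2sL'}F(s)$ is bounded and holomorphic on the half-plane $\operatorname{Re}s\le\kappa$. The Phragmén–Lindelöf principle gives the claim. ∎

### 5.2 Trees and Determinants

Let $T$ range over the spanning trees on $\{1,\dots,k\}$ with directed edges and all in-degrees at most two. For $v\ne1$, let the *parent* $p=p(v)$ be the neighbour of $v$ on the path to $1$, regardless of directions. Put
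$$W_T(v)=\begin{cases}\ell_p\,H_{pv}\,e^{\kappa\beta_{pv}}&\text{if the edge is }p\to v,\\[2pt]\ell_v\,H_{pv}\,(\eta_v/\eta_p)^\gamma\,e^{\kappa\beta_{vp}}&\text{if the edge is }v\to p.\end{cases}$$

We also need the following square matrices. The rows are indexed by $v=2,\dots,k$ and are given arbitrary colours. The columns are indexed by any $k-1$ of the $2k$ slots, also with arbitrary colours. For a slot at the vertex $w$, the entry in row $v$ is
$$\frac{e^{s\beta_{vw}}\,\eta_v^\gamma\,\eta_w^{1-\gamma}}{\bar z_v-z_w}\tag{5.1}$$
if the colours agree, and zero otherwise. Let $D$ be the supremum of the absolute values of their determinants, for $\operatorname{Re}s=\kappa$ and $z_v\in B(\zeta_v)$.

**Lemma 5.3.** *For $\operatorname{Re}s=\kappa$,*
$$\|F(s)\|_r\le r^2\big(Cr^{-2}\|\Pi\|_{2r}\big)^k\,D\sum_T\prod_{v\ne1}\frac{W_T(v)\,\mathrm d\mu(z_v)}{\rho(z_v,z_{p(v)})}.$$

*Proof:* Since $\operatorname{div}\Pi=0$, the operator $\tau_{vv}$ annihilates $\prod_w\Pi(x^{(w)},\theta^{(w)})$. We may therefore allow $w=v$ in the second summand of (3.1) without changing $F(s)$. We do so before expanding in monomials.

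Now fix a monomial at each vertex, and choose the $\ell_v$ legs that are used by edges. For a monomial of degree $m$, these choices have total weight $\binom m{\ell_v}r^{m-\ell_v}\le(2r)^mr^{-\ell_v}$. Summing over all choices gives at most $r^{2-2k}\|\Pi\|_{2r}^k$. A chosen leg of colour $c$ at $v$ acts as the operator $\sum_we^{s\beta_{vw}}\omega_{vw}\,\partial/\partial\theta_c^{(w)}$.

Insert (3.1) and use the coframe $\mathrm dz_v,\mathrm dy_v$ with $v\ge2$. The form $\mathrm dy_v$ can only come from a leg at $v$. So exactly one leg at each $v\ge2$ takes the second summand, and there are at most $\prod(1+\ell_v)\le e^{2k}$ ways to select these legs.

The other $k-1$ legs contribute forms $\mathrm dz_v-\mathrm dz_w$. Their product is $\pm\mathrm dz_2\wedge\dots\wedge\mathrm dz_k$ if the edges form a spanning tree $T$, and zero otherwise. A given $T$ arises from at most $2^{k-1}\prod_{v\to w}\ell_v$ choices of legs and slots.

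The selected legs now act as $k-1$ odd derivations on the product of the remaining $k+1$ slots. For each of the at most $(k+1)^2$ pairs of free slots, the result is a determinant. Its entries are $e^{s\beta_{vw}}/(\bar z_v-z_w)$ for equal colours, and zero otherwise.

Finally, passing from Lebesgue measure to $\prod\mathrm d\mu(z_v)$ costs at most $C^k\prod_v\eta_v^2$, that is, one factor $\eta$ for every slot. Since $\eta_1=1$ and each $v\ne1$ has one parent,
$$\prod_v\eta_v^2=\prod_{(v\to w)\in T}\eta_w\cdot\prod_{v\ne1}\eta_v^\gamma\prod_{\text{columns}}\eta^{1-\gamma}\cdot\prod_{(v\to p(v))\in T}\Big(\frac{\eta_v}{\eta_{p(v)}}\Big)^\gamma\cdot\prod_{\text{free}}\eta^{1-\gamma}.$$
The first product turns each $|G|$ into at most $CH/\rho$. The next two produce the entries (5.1). The fourth is part of $W_T$. A free slot at $v$ contributes $\eta_v^{1-\gamma}e^{\kappa f_v}$, which is at most $C^k$, because $f_v\le\log(1/\eta_v)+\pi k$ by Lemmas 3.2 and 3.5. ∎

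**Lemma 5.4.** *There is $c_0>0$, depending only on $n$, such that $D\le C^k\prod_{\zeta\in\mathcal Z}\nu(\zeta)^{\nu(\zeta)}e^{-c_0\nu(\zeta)^2}$.*

*Proof:* Divide each column at $w$ by $\sqrt{\nu(\zeta_w)}$. A box contains at most $2\nu(\zeta)$ slots, so this costs at most $\prod\nu(\zeta)^{\nu(\zeta)}$. Expand row $v$ by
$$\frac1{\bar z_v-z_w}=\sum_{m\ge0}\Big(\frac{\bar\zeta_v-\bar z_v}{\eta_v}\Big)^m\frac{\eta_v^m}{(\bar\zeta_v-z_w)^{m+1}}.$$
The expression in parentheses has modulus at most $2^{-1/2}$.

The $m$-th coefficient row depends only on $m$, on $\zeta_v$ and on the colour of $v$. Since $|\bar\zeta_v-z_w|\ge\eta_v$, Lemmas 3.2 and 3.3 bound its squared Euclidean norm by
$$C\sum_{\zeta\in\Lambda}h(\zeta,\zeta_v)^{2\gamma}\,h(\zeta_v,\zeta)^{2(1-\gamma-\kappa)}\le C.$$
By Hadamard's inequality, every determinant of coefficient rows is at most $C^k$.

Such a determinant vanishes unless rows with the same box and the same colour have different indices $m_v$. A class of $N$ such rows then has $\sum m_v\ge N(N-1)/2$. There are $n$ colours, so altogether $\sum_vm_v\ge\frac1{2n}\sum_\zeta\nu(\zeta)^2-Ck$. Write $2^{-\sum m_v/2}$ as the square of $2^{-\sum m_v/4}$. Use this lower bound in one factor, and sum the other over all $m_v$. ∎

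### 5.3 Summation

**Lemma 5.5.** *For every $\varepsilon>0$,*
$$\sum_T\prod_{v\ne1}W_T(v)\le C_\varepsilon^k\,e^{-\kappa'L'}\prod_{\zeta\in\mathcal Z}\nu(\zeta)^{2\nu(\zeta)}e^{\varepsilon\nu(\zeta)^2}.$$

*Proof:* A nonempty set of vertices not containing $1$ contains a vertex whose parent lies outside it. Applying this to the sets $S_z$ gives $\sum_{v\neq1}\beta_{p(v)v}\ge L'$. We thus gain the factor $e^{-\kappa'L'}$ if we multiply each $W_T(v)$ by $e^{\kappa'\beta_{p(v)v}}$.

For an edge $p\to v$, the modified weights sum over all $p$ to at most $C(1+u(\zeta_v))$. This is Lemma 3.5 with $\sigma=\kappa+\kappa'$.

For an edge $v\to p$, use $\eta_v/\eta_p=h(\zeta_p,\zeta_v)/h(\zeta_v,\zeta_p)$. The modified weight is at most
$$C\ell_v\,h(\zeta_v,\zeta_p)^{1-\gamma-\kappa}\,h(\zeta_p,\zeta_v)^{1+\gamma-\kappa'}\le C\ell_v\,H_{pv}^{21/40}.$$
Divide it by $\nu(\zeta_p)$. In-degrees are at most two, so these divisions cost at most $\prod\nu(\zeta)^{2\nu(\zeta)}$ in total. The sum over $p$ is then at most $C\ell_v\,u_1(\zeta_v)$, where $u_1(\zeta)=\sum_{\zeta'\in\mathcal Z}H(\zeta,\zeta')^{21/40}$.

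Now let every $v\ne1$ choose its parent and the direction of its edge independently. The remaining sum is at most $C^k\prod_{\zeta\in\mathcal Z}(1+u(\zeta)+u_1(\zeta))^{\nu(\zeta)}$. Finally,
$$\nu\log(1+u+u_1)\le\varepsilon\nu^2+C_\varepsilon\big(\sqrt u+u_1\big),$$
and $\sum_{\mathcal Z}(\sqrt u+u_1)\le Ck$ by Lemmas 3.3 and 3.5. ∎

*Proof of Theorem 5.1:* The integral of $\rho(z,w)^{-1}\mathrm d\mu(z)$ over a box is bounded uniformly in $w$ and in the box. Removing leaves one at a time, the product of the factors $\rho^{-1}$ along any tree has integral at most $C^k$ over the chosen boxes.

Combine Lemmas 5.2 to 5.5 with $\varepsilon=c_0/2$. We have $\nu^{3\nu}e^{-c_0\nu^2/2}\le C$, $|\mathcal Z|\le k$ and $L'\ge L-\pi k$. Hence the integral of $\|\Omega_{k,\ell}\|_r$ over the chosen boxes is at most
$$r^2\big(Cr^{-2}\|\Pi\|_{2r}\big)^k\,e^{-11L/10}.$$
Summation over $\zeta_2,\dots,\zeta_k$ gives $C^kk!$ by Lemma 3.4. The sum over $\ell$ and the choice of the highest vertex cost another $C^k$. ∎

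## 6 Convergent Quantizations

### 6.1 The Relations

*Proof of Main Theorem I:* The bound on $R_k^{ab}$ follows from Lemma 4.2 and Theorem 5.1, applied to $\tilde\Pi$.

Proposition 4.1 for $\tilde\Pi$ gives a solution $\hat x_1,\dots,\hat x_n$ of (1.1) for the product $\star_{\tilde\Pi}$. This product preserves the degree in $x_0$. Setting $x_0=0$ is therefore a homomorphism onto its restriction to $\mathbb C[[x_1,\dots,x_n]][[\lambda]]$. By Proposition A.1, that restriction is naturally equivalent to $\star_\Pi$. We obtain natural elements $\hat x_c=x_c+O(\lambda)$ that satisfy (1.1) for $\star_\Pi$.

If $x_c$ has weight one and $\lambda$ has weight two, then $\star_\Pi$ does not lower weights. So $X_c\mapsto\hat x_c$ extends to a continuous homomorphism $\Phi$. Modulo $\lambda$ it is abelianization, hence $\Phi$ is surjective.

Let $I$ be the ideal of the relations, and suppose $\Phi(f)=0$. Then $f|_{\lambda=0}$ lies in the commutator ideal, so $f\in I+\lambda f'$ for some $f'$. The target has no $\lambda$-torsion, so $\Phi(f')=0$. Iterating gives $f\in I$. ∎

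### 6.2 Quantization over Convergent Power Series

Let $\mathcal F_\varepsilon$ be the Banach algebra of series with finite $\ell^1$-norm, where the $X_c$ and $\lambda$ all have weight $\varepsilon$. Then $\mathcal F=\bigcup_{\varepsilon>0}\mathcal F_\varepsilon$.

*Proof of Main Theorem II:* Each Taylor coefficient of $\Phi(f)$ depends on finitely many coefficients of $f$. So $\ker\Phi\cap\mathcal F_\varepsilon$ is closed, and $\Phi(\mathcal F_\varepsilon)$ is a Banach algebra. Density is clear. The algebra $\mathscr A_\Pi$ is torsion-free, hence flat, over $\mathbb C\{\lambda\}$.

Reduction modulo $\lambda$ maps $\mathscr A_\Pi$ onto $\mathbb C\{x\}$. Suppose that $f\in\mathcal F$ and $\Phi(f)=O(\lambda)$. A word of length $N$ can be sorted by at most $N^2$ adjacent transpositions. After decreasing $\varepsilon$, we can thus write $f|_{\lambda=0}$ as an absolutely convergent combination of terms $w[X_a,X_b]w'$, with words $w,w'$. Replace each commutator by the right-hand side of (1.1), which lies in $\lambda\mathcal F$ by Main Theorem I. This shows $\Phi(f)\in\lambda\mathscr A_\Pi$, and so $\mathscr A_\Pi/\lambda\mathscr A_\Pi=\mathbb C\{x\}$.

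It remains to treat a biholomorphic germ $\phi$ fixing $0$. Linear maps are covered by naturality, so assume that $\phi'(0)$ is the identity. Put $\phi_t(x)=\phi(tx)/t$ and $\Pi_t=(\phi_t)_*\Pi$ for $0\le t\le1$. The lifts
$$(x_0,x)\mapsto\big(x_0/\det\phi_t'(x),\ \phi_t(x)\big)$$
preserve volume, so they carry $\tilde\Pi$ to $\tilde\Pi_t$. They are generated by divergence-free vector fields $Y_t$ that vanish to second order at $0$.

By the $L_\infty$-relations, the cobar differentials satisfy $\partial_t\delta_t=[\delta_t,\mathcal D_t]$. Here $\mathcal D_t$ is, up to sign, the derivation dual to $\sum_k\frac{\lambda^k}{k!}\mathcal U_{k+1}(Y_t,\tilde\Pi_t,\dots,\tilde\Pi_t)$. It raises weights if $X_I$ has weight $|I|$ and $\lambda$ has weight three. So $\partial_t\Psi_t=\Psi_t\mathcal D_t$ with $\Psi_0=\mathrm{id}$ defines automorphisms, and they satisfy $\Psi_t\delta_t=\delta_0\Psi_t$. Restricting to degree zero in $x_0$, we see that $\Psi_1$ carries the ideal of relations of $\Pi_1$ onto that of $\Pi$.

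We claim that $\Psi_1$ preserves $\mathcal F$. Add one more pair of variables $x_*,\theta_*$. Up to signs, the coefficient of $\lambda^k$ in $\mathcal D_tX_c$ is the part linear in $\epsilon$ of $P_{k+1}^{c*}(\tilde\Pi_t+\epsilon Y_t\theta_*)$. This bivector field is divergence-free. By Lemma 4.2, Theorem 5.1 and Cauchy's estimate in $\epsilon$, the series $\mathcal D_tX_c$ are bounded in some $\mathcal F_{\varepsilon_0}$, uniformly in $t$. They have no constant term.

The elements $X_c(t)=\Psi_t(X_c)$ solve the differential equation
$$\partial_tX_c(t)=(\mathcal D_tX_c)\big(X(t),\lambda\big).$$
For small $\varepsilon$, this equation has a solution in $\mathcal F_\varepsilon$ on all of $[0,1]$, with norm $O(\varepsilon)$. Hence $\Psi_1(\mathcal F)\subseteq\mathcal F$. Reversing time gives the same for $\Psi_1^{-1}$. Therefore $\mathscr A_{\Pi_1}\cong\mathscr A_\Pi$. ∎

### 6.3 Fixed Values of Planck's Constant

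*Proof of Main Theorem III:* By naturality, $\star_\Pi$ does not lower the degree in $x$, the $\hat x_c$ have no terms of degree zero, and the $R_k^{ab}$ contain only words of length at least two.

The symmetrized monomials of degree greater than $d$ are therefore mapped by $\Phi$ onto a topological basis of $(x)^{d+1}[[\lambda]]$. All words of length greater than $d$ are mapped into this space.

Let $V_d$ be the finite-dimensional quotient of $\mathbb C\langle X\rangle$ by these words, and let $S_d\subseteq V_d$ be spanned by the symmetrized monomials. By Main Theorem I and the preceding paragraph, $V_d[[\lambda]]$ is the direct sum of $S_d[[\lambda]]$ and the ideal $I_d$ of the relations.

This ideal is spanned by finitely many vectors that converge on $\Delta$. Hence the decomposition holds over the field of meromorphic functions on $\Delta$. The projection onto $S_d$ along $I_d$ is meromorphic on $\Delta$ and regular at $0$.

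Outside a discrete subset of $\Delta\setminus\{0\}$, this projection is regular and $I_d(\hbar)$ has its generic dimension. There $S_d\cong V_d/I_d(\hbar)$, which is the quotient of $\mathscr A_\hbar$ by the closed ideal generated by the words of length $d+1$. Remove these discrete sets for all $d$ and pass to the inverse limit.

The coefficients of $f\star_\hbar g$ are finite combinations of matrix entries of the projections, so they are meromorphic on $\Delta$ and regular at $0$. The composition of symmetrization with $\Phi$ identifies the expansion at $\hbar=0$ with $\star_\Pi$. ∎

## A The Star Product of the Modular Extension

**Proposition A.1.** *The restriction of $\star_{\tilde\Pi}$ to $\mathbb C[[x_1,\dots,x_n]][[\lambda]]$ is naturally equivalent to $\star_\Pi$.*

*Proof:* Consider the Poisson structures
$$\Pi_\varepsilon=\Pi+(\operatorname{div}\Pi)(1+\varepsilon x_0)\theta_0.$$
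In this appendix graphs act on functions of $x$, so an edge of colour $c$ differentiates its target with respect to $x_c$. Call a vertex *marked* if it carries the second summand of $\Pi_\varepsilon$. A marked vertex emits one edge of colour $0$ and can receive at most one.

If the arguments do not depend on $x_0$, every marked vertex must receive such an edge, and then it contributes a factor $\varepsilon$. So $\star_{\Pi_\varepsilon}$ restricts to a product $\star_\varepsilon$ on these functions. We have $\star_0=\star_\Pi$, and $\star_1$ is the restriction of $\star_{\tilde\Pi}$.

Let $Y=y(x_0)\,\partial/\partial x_0$ with
$$y=\frac{(1+\varepsilon x_0)\log(1+\varepsilon x_0)-\varepsilon x_0}{\varepsilon^2}\in\mathbb C[\varepsilon][[x_0]].$$
Then $(1+\varepsilon x_0)y'-\varepsilon y=x_0$, which means $\partial_\varepsilon\Pi_\varepsilon=-\mathscr L_Y\Pi_\varepsilon$. By the $L_\infty$-relations, $\partial_\varepsilon\star_{\Pi_\varepsilon}$ is, up to sign, the Hochschild coboundary of
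$$\mathcal Y=\sum_{k\ge0}\frac{\lambda^k}{k!}\,\mathcal U_{k+1}(Y,\Pi_\varepsilon,\dots,\Pi_\varepsilon).$$
We show that $\mathcal Y$ preserves the functions independent of $x_0$. Its term with $k=0$ vanishes on them, so integration over $0\le\varepsilon\le1$ then gives the equivalence.

A graph with $j$ marked vertices has $j+1$ edges of colour $0$. Some number $m\ge1$ of them must end at $Y$, and its dependence on $x_0$ is $y^{(m)}(1+\varepsilon x_0)^{m-1}$. For $m\ge2$ this is constant, because $y''=1/(1+\varepsilon x_0)$.

For $m=1$, the vertex $w$ of $Y$ has one incoming edge from some $z_1\in\mathbb H$ and one outgoing edge to some $z_2\in\mathbb H$. The weight then contains the factor $\int_w\omega(z_1,w)\wedge\omega(w,z_2)$. In the disc coordinate $q=(w-z_1)/(w-\bar z_1)$, this is a multiple of
$$\int_{|q|<1}q^{-1}\,\overline{g(q)}\,\mathrm d^2q,\qquad\text{where}\quad g\,\mathrm dq=\frac{\mathrm dw}{w-\bar z_2}.$$
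The function $g$ is holomorphic and integrable on the disc, so the angular integral vanishes. Hence these graphs do not contribute. ∎
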